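\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}

\title[Spectral determination of spheres of revolution]{Spectral determination of nearly round spheres of revolution among all closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

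\begin{document}

\begin{abstract}
We prove that an ellipsoid of revolution in $\R^3$ of small eccentricity is determined by its Laplace--Beltrami spectrum among all closed Riemannian manifolds. The same holds for every member of an open set of smooth mirror symmetric metrics of revolution on the two-sphere. No symmetry, analyticity or condition on the length spectrum is imposed on the competing manifold. We first prove a local trace formula, which identifies the wave kernel on the diagonal near time $2\pi$ with a perturbed Abel transform. Its inversion controls the symmetric part of the difference of two isospectral metrics. A trace inequality for eigenvalue clusters and a heat invariant control the rest.
\end{abstract}

\maketitle

\section{Introduction}

We show that an infinite-dimensional family of spheres of revolution, including all nearly round ellipsoids of revolution, is spectrally determined. Here a closed Riemannian manifold is called \emph{spectrally determined} if every smooth closed Riemannian manifold with the same Laplace--Beltrami eigenvalues, counted with multiplicity, is isometric to it. We know of no earlier example on the two-sphere other than the round metrics.

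The method comes from the proof of spectral rigidity for spherically symmetric manifolds with boundary by de~Hoop, Ilmavirta and Katsnelson~\cite{dHIK}. They use a trace formula to pass from eigenvalues to travel times, identify the variation of the travel times with an Abel-type transform of the radial perturbation, and invert that transform. Their argument follows periodic rays through a deformation that preserves the symmetry. We use the same three steps, but apply them to the wave kernel on a whole interval of times. In this form they involve the geodesics of the symmetric metric only, so the competitor can be arbitrary.

Let $g_0$ be the round metric on the unit sphere $S^2\subset\R^3$, let $z=x_3$, and write $g_u=e^{2u}g_0$. Let $\Gamma\cong O(2)\times\mathbb Z_2$ be the subgroup of $O(3)$ preserving the $z$-axis. We denote by $\cZ$ the space of smooth real $\Gamma$-invariant functions on $S^2$, with the $C^\infty$ topology. These are the smooth even functions of $z$. By uniformization, the metrics $g_u$ with $u\in\cZ$ represent all smooth spheres of revolution with an equatorial mirror symmetry. For $\psi\in\cZ$ put
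\begin{equation}\label{eq:funk}
\cR\psi(q)=\int_0^{2\pi}\psi\bigl(\sqrt{1-q}\,\sin t\bigr)\dd t,\qquad 0\le q\le1 .
\end{equation}
This is the integral of $\psi$ over a great circle whose squared angular momentum about the axis is $q$. We say that $\psi$ satisfies the \emph{precession condition} if $(\cR\psi)'$ has no zero in $[0,1]$. This is an open condition. It holds, for example, when $\psi=f(z^2)$ and $f'$ has no zero in $[0,1]$.

Br\"uning and Heintze~\cite{BH} proved that a mirror symmetric sphere of revolution is determined by its spectrum among surfaces of the same kind. Zelditch~\cite{Z98} proved uniqueness within a class of analytic spheres of revolution with simple length spectrum, without the mirror symmetry. In the introduction of that paper he raised the problem of removing the assumption that the second metric is one of revolution. He noted that the round metric was the only one on $S^2$ known to be determined in this sense, even among analytic metrics with simple length spectrum. The audibility of symmetry is raised again in~\cite{Z14}. For partial results of Forni--Zelditch and of Siburg see~\cite[section~8.2]{Z04}. Abbondandolo and Mazzucchelli~\cite{AM} recently solved the marked length spectrum problem for spheres of revolution with one equator, again within the symmetric class. The classical spectrally determined manifolds include flat two-tori and round spheres of dimension at most six; see the survey~\cite{DH}. The closest analogue of our result is the theorem of Hezari and Zelditch~\cite{HZ22} that ellipses of small eccentricity are determined among smooth plane domains. Their proof uses a local classification of integrable billiards. Ours uses no classification of integrable systems.

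Our main results are the following.

\begin{theorem}\label{thm:main}
Let $\psi_*\in\cZ$ satisfy the precession condition. There are an open neighborhood $\mathcal U\subset\cZ$ of $\psi_*$ and a number $\eps_0>0$ such that $(S^2,e^{2\eps\psi}g_0)$ is spectrally determined for all $\psi\in\mathcal U$ and all $\eps\in(0,\eps_0)$.
\end{theorem}

\begin{theorem}\label{thm:ellipsoid}
There is $c_0>0$ such that the surface
\[
\{x\in\R^3;\ x_1^2+x_2^2+x_3^2/c^2=1\}
\]
with its induced metric is spectrally determined whenever $\abs{c-1}<c_0$.
\end{theorem}

The functions $\eps\psi$ in theorem~\ref{thm:main} form an open subset of $\cZ$. The precession condition can also be checked from the curvature.

\begin{corollary}\label{cor:curvature}
Let $u_\tau\in\cZ$ be a smooth family with $u_0=0$. Suppose that the derivative at $\tau=0$ of the Gaussian curvature of $g_{u_\tau}$ is non-constant and weakly monotone from the equator to a pole. Then $(S^2,g_{u_\tau})$ is spectrally determined for all sufficiently small $\tau\neq0$.
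\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} solves Zelditch's problem for the surfaces that it covers, with all smooth competitors allowed. We do not treat surfaces far from the round sphere, or surfaces of revolution without mirror symmetry. The proof is by contradiction and gives no numerical value for $\eps_0$ or $c_0$.
\end{remark}

Suppose that $u=\eps\psi$ and that $g_{u+h}$ is isospectral to $g_u$. The proof that $h=0$, after a normalization, has three ingredients:
\begin{itemize}
\item A local trace formula and an Abel inversion give $\int wh=O(\norm h^2/\eps)$ for every $w\in\cZ$.
\item Ky Fan's inequality in the eigenvalue clusters improves this to $o(\norm h^2/\eps)$.
\item The $L^2$ norm of the curvature is a spectral invariant. Its gradient at $u$ lies in $\cZ$ and has size $\eps$, so its first variation is $o(\norm h^2)$. Its second variation is at least a positive multiple of $\norm h^2$.
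\end{itemize}

\subsection*{Outline of the proof}
In section~\ref{sec:prelim} we describe the eigenvalue clusters and state the local trace formula, which is proved in section~\ref{sec:trace}. In section~\ref{sec:main} we carry out the three steps above and prove theorem~\ref{thm:main}. Appendix~\ref{app:order} contains a lemma on spherical harmonics. Theorem~\ref{thm:ellipsoid} and corollary~\ref{cor:curvature} are deduced in appendix~\ref{app:examples}.

Besides~\cite{dHIK}, we borrow the following ideas. The relation between clusters and integrals over great circles is due to Weinstein~\cite{We} and Guillemin~\cite{Gu}. The variation of the wave trace was used for rigidity in~\cite{HZ12}. The use of the determinant and heat invariants to control a conformal factor is due to Osgood, Phillips and Sarnak~\cite{OPS1,OPS2}. Uniqueness through an extremal property of spectral invariants appears in~\cite{Wa} for plane domains, and in~\cite{DHV,GUW} for radial semiclassical potentials.

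\section{Eigenvalue Clusters and the Wave Kernel}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}
We write $\Delta\ge0$ and $\mathrm dA$ for the Laplacian and the area form of $g_0$. Integrals over $S^2$ and function spaces refer to $g_0$. The metric $g_v$ has Laplacian $\Delta_v=e^{-2v}\Delta$ and curvature $K_v=e^{-2v}(1+\Delta v)$.

Put $r=1-z^2$. By Whitney's theorem~\cite{Wh}, a smooth even $\pi$-periodic function of $s$ is a smooth function of $\sin^2s\in[0,1]$, and $k$ derivatives in the new variable are bounded by $2k$ derivatives in the old one. The same holds with parameters. In particular we may regard $w\in\cZ$ as a smooth function of $r\in[0,1]$.

In sections~\ref{sec:prelim}--\ref{sec:main} we fix $\psi_*$ satisfying the precession condition and a sequence
\begin{equation}\label{eq:seq}
u_n=\eps_n\psi_n,\qquad 0<\eps_n\to0,\qquad \psi_n\to\psi_*\ \text{in }\cZ .
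\end{equation}
We suppress the index $n$. Statements about $u$ are meant for large $n$, limits are taken as $n\to\infty$, and constants $C$ are independent of $n$.

\subsection{Eigenvalue clusters}
Let $\cH_l$ be the space of real spherical harmonics of degree $l\ge1$. Under $\Gamma$ it splits into pairwise inequivalent irreducible subspaces $\cH_{l,m}$ of azimuthal order $m=0,\dots,l$. Let $\Pi_l$ and $\Pi_{l,m}$ be the orthogonal projections. Let $S_{l,m}\in\cZ$ be the sum of the squares of an orthonormal basis of $\cH_{l,m}$.

The function $S_{l,m}$ is a multiple of the square of the associated Legendre function $P_l^m(z)$. It is thus a polynomial in $r$ of degree $l$, vanishing to order exactly $m$ at $r=0$. Hence $S_{l,0},\dots,S_{l,l}$ span the polynomials in $r$ of degree at most $l$. If $Y_i$ is an orthonormal basis of $\cH_l$, the tensor $\sum_i\mathrm dY_i\otimes\mathrm dY_i$ is $O(3)$-invariant, and so it is a positive multiple of $g_0$. Evaluating it on the generator of rotations about the axis gives
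\begin{equation}\label{eq:sumrule}
\sum_{m=0}^l m^2S_{l,m}=c_l\,r,\qquad c_l>0 .
\end{equation}

The operator $\Delta_v$ is unitarily equivalent to $P_v=e^{-v}\Delta e^{-v}$ on $L^2$. Since $H^2(S^2)$ is a Banach algebra, $P_v\colon H^2\to L^2$ depends smoothly on $v\in H^2$. For fixed $l$ and small $v\in H^2$ define symmetric operators on $\cH_l$ by
\[
M_j(v)=\frac1{2\pi\ii}\oint_{\abs{\zeta-l(l+1)}=1}\zeta^j\,\Pi_l(\zeta-P_v)^{-1}\dd\zeta,
\qquad N_l=M_0^{-1/2}M_1M_0^{-1/2}.
\]
If $\Pi(v)$ is the spectral projection of $P_v$ for this contour, then $\Pi(v)M_0^{-1/2}$ maps $\cH_l$ isometrically onto the range of $\Pi(v)$. Therefore the eigenvalues of $N_l(v)$ are the $2l+1$ eigenvalues of $\Delta_v$ inside the contour. The map $N_l$ is smooth and $O(3)$-equivariant. Put
\[
\cF_{l,m}(v)=\Tr\bigl(\Pi_{l,m}N_l(v)\bigr).
\]

\begin{lemma}\label{lma:gradient}
We have $\mathrm dN_l(0)h=-2l(l+1)\Pi_lh\Pi_l$. Moreover $\mathrm d\cF_{l,m}(u)h=\int w_{l,m}h\dd A$, where $w_{l,m}\to-2l(l+1)S_{l,m}$ in $\cZ$.
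\end{lemma}

\begin{proof}
The derivative of $P_v$ in the direction $h$ is $-hP_v-P_vh$. At $v=0$ the residue theorem gives $\mathrm dM_0=0$ and $\mathrm dM_1h=-2l(l+1)\Pi_lh\Pi_l$. This proves the first claim.

Let $f_1,f_2\in\cH_l$ and $R=(\zeta-P_u)^{-1}$. The derivative of $\int f_1(\zeta-P_v)^{-1}f_2\dd A$ at $v=u$ is
\[
-\int h\,\bigl[(Rf_1)(P_uRf_2)+(Rf_2)(P_uRf_1)\bigr]\dd A .
\]
By elliptic regularity the bracket converges in $C^\infty$ to its value at $v=0$, uniformly on the contour. The chain rule gives the existence and convergence of $w_{l,m}$. This function lies in $\cZ$ because $\cF_{l,m}$ and $u$ are $\Gamma$-invariant.
\end{proof}

For $\psi\in\cZ$ the operator $\Pi_l\psi\Pi_l$ acts on $\cH_{l,m}$ as a scalar $b_{l,m}(\psi)$. The next lemma is proved in appendix~\ref{app:order}.

\begin{lemma}\label{lma:order}
There is $l_0$ such that $m\mapsto b_{l,m}(\psi_*)$ is strictly monotone on $\{0,\dots,l\}$ for every $l\ge l_0$.
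\end{lemma}

\subsection{The local trace formula}
Let $0=\lambda_0^2<\lambda_1^2\le\cdots$ be the eigenvalues of $\Delta_u$, with $\lambda_j\ge0$. Let $e_j$ be corresponding real eigenfunctions, orthonormal for $e^{2u}\mathrm dA$. For each $x\in S^2$ we consider the distribution in $t$
\[
W(t,x)=-2\sum_{j\ge1}\frac{\cos(t\lambda_j)}{\lambda_j}\,e_j(x)^2 .
\]
Let $L$ be the $g_u$-length of a closed meridian, so that $L\to2\pi$. By the precession condition we can fix a diffeomorphism $G\colon\R\to\R$ with
\[
G(q)=\cR\psi_*(q)-\cR\psi_*(0)\qquad\text{for }q\in[0,1].
\]
We use the probability measure $\mathrm d\mu(y)=\pi^{-1}(y(1-y))^{-1/2}\dd y$ on $[0,1]$.

\begin{proposition}\label{prop:trace}
For $\abs{t-2\pi}<1/10$ and $r=1-x_3^2$ we have
\begin{equation}\label{eq:trace}
W(t,x)=\int_0^1\Bigl[b(r,y)\,\delta\bigl(t-T(r,y)\bigr)+k\bigl(r,y,t-T(r,y)\bigr)\Bigr]\dd\mu(y),
\end{equation}
where the real functions $T$, $b$ and $k$ have the following properties:
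\begin{itemize}
\item $T(r,y)=L+\eps\,G\bigl(ryD(r,y)\bigr)$, with $D\to1$ in $C^\infty([0,1]^2)$;
\item $b\to1$ in $C^\infty([0,1]^2)$;
\item $k(r,y,s)$ is smooth for $0<\abs s\le1/5$, and for every $j\ge0$
\begin{equation}\label{eq:kbound}
\abs{\partial_r^jk}\le C_j\log(1/\abs s),\qquad \abs{\partial_s\partial_r^jk}\le C_j/\abs s .
\end{equation}
\end{itemize}
\end{proposition}

For the round metric the leading term is $\delta(t-2\pi)$. The perturbation spreads this singularity over an interval of length comparable to $\eps$.

\section{Proof of the Local Trace Formula (proposition~\ref{prop:trace})}\label{sec:trace}

\subsection{The wave kernel in midpoint coordinates}
Consider the kernel
\[
E(t,x_+,x_-)=\sum_{j\ge1}\lambda_j^{-1}e^{\ii t\lambda_j}e_j(x_+)e_j(x_-),\qquad\abs{t-2\pi}\le1/4 .
\]
We use the standard description of the wave group; see~\cite{DG} and~\cite[section~29.1]{Ho}. The kernel $E$ is a classical Lagrangian distribution, and for fixed $t$ it defines a Fourier integral operator of order $-1$. Its Lagrangian $\Lambda$ consists of the points $(t,\tau;x_+,\eta_+;x_-,-\eta_-)$ such that $\tau=\abs{\eta_+}_{g_u}$ and the unit speed geodesic flow takes $(x_+,\eta_+)$ to $(x_-,\eta_-)$ in time $t$. The subprincipal symbol of $\sqrt{\Delta_u}$ vanishes. Hence the principal symbol of $E$ is a positive half-density times a locally constant Maslov factor.

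This description is uniform along the sequence~\eqref{eq:seq}. Indeed, for short times it is obtained by solving eikonal and transport equations and removing the error with Duhamel's formula. A fixed number of compositions then reaches the times considered here. At each step every seminorm of the amplitude and of the smooth error is bounded in terms of finitely many derivatives of the metric. The principal symbol is given by the flow, so it converges to that of the round metric.

Near the diagonal we use the coordinates
\[
x_\pm=\exp_x(\pm X/2),\qquad X\in T_xS^2,\quad\abs X<1,
\]
where $\exp$ is the round exponential map. Let $\xi\in T_x^*S^2$ be dual to $X$. For the round metric, $(t,x,\xi)$ with $\xi\ne0$ are global coordinates on $\Lambda$, and $X=-(t-2\pi)\xi/\abs\xi$ there. By homogeneity and compactness they remain global coordinates for $g_u$. Let $\sigma(t,x,\xi)$ be the function $-X\cdot\xi$ on $\Lambda$. It is homogeneous of degree one in $\xi$ and converges to $(t-2\pi)\abs\xi$ with all derivatives on $\abs\xi=1$.

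The canonical one-form vanishes on a conic Lagrangian. It follows that $X\cdot\xi+\sigma(t,x,\xi)$ is a non-degenerate phase function parametrizing $\Lambda$. A Lagrangian distribution can be represented with any such phase function~\cite[section~25.1]{Ho}, so
\begin{equation}\label{eq:osc}
E(t,x_+,x_-)=\int_{T_x^*S^2}e^{\ii(X\cdot\xi+\sigma(t,x,\xi))}a(t,x,\xi)\dd\xi+E_\infty(t,x,X).
\end{equation}
Here $E_\infty$ is bounded in $C^\infty$, and $a$ is bounded in the classical symbols of order $-1$ and vanishes for $\abs\xi\le1$. The amplitude may be taken independent of $X$, since $X=-\partial_\xi\sigma$ on the critical set.

The leading term $a_{-1}$ of $a$ is real. To see this, note that it has no zeros and that its argument is a locally constant multiple of $\pi/4$, by the description of the principal symbol. Since $\sqrt{l(l+1)}=l+\frac12+O(1/l)$, the operator $e^{2\pi\ii\sqrt\Delta}$ equals $-I$ modulo an operator of order $-1$. Thus
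\begin{equation}\label{eq:leading}
a_{-1}(2\pi,x,\xi)\to-(2\pi)^{-2}\abs\xi^{-1},
\end{equation}
and the argument of $a_{-1}$ is $\pi$.

\subsection{Symmetry reduction}
The kernel $E$ is invariant under $\Gamma$. It is also invariant under $X\mapsto-X$, which exchanges $x_+$ and $x_-$. Hence $\sigma$ is invariant under $\Gamma$ and under $\xi\mapsto-\xi$. By averaging~\eqref{eq:osc} we may assume that $a$ and $E_\infty$ have the corresponding symmetries.

Write
\[
x(\vartheta)=(\sin\vartheta,0,\cos\vartheta),\qquad
\xi=\lambda\bigl(\cos\theta\;x'(\vartheta)+\sin\theta\;(0,1,0)\bigr).
\]
The three coordinate reflections and $\xi\mapsto-\xi$ send $(\vartheta,\theta)$ to
\[
(-\vartheta,\pi-\theta),\quad(\vartheta,-\theta),\quad(\pi-\vartheta,\pi-\theta),\quad(\vartheta,\theta+\pi).
\]
An invariant function is therefore even and $\pi$-periodic in $\vartheta$ and in $\theta$ separately. By Whitney's theorem, $\sigma$ and $a$ are smooth functions of $t$, $\lambda$ and
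\[
r=\sin^2\vartheta\in[0,1],\qquad y=\sin^2\theta\in[0,1],
\]
and the uniform estimates are preserved. The great circle through $x$ in the direction $\xi$ has angular momentum $\sin\vartheta\sin\theta$, whose square is $ry$.

By the implicit function theorem we can write
\[
\sigma=\lambda\,\varrho(t,r,y)\,\bigl(t-T(r,y)\bigr),
\]
with $\varrho\to1$ and $T\to2\pi$ in $C^\infty$.

\subsection{Travel times}
The next lemma is our version of the formula for the variation of length used in~\cite[section~4]{dHIK}. The geodesics in it need not be closed.

\begin{lemma}\label{lma:time}
We have $T(r,y)=L$ if $ry=0$, and $(T-L)/\eps\to G(ry)$ in $C^\infty([0,1]^2)$.
\end{lemma}

\begin{proof}
If $ry=0$, then $\xi$ is tangent to a meridian, which is a closed geodesic of length $L$. The point of $\Lambda$ with coordinates $(L,x,\xi)$ then has $X=0$. So $\sigma=0$ there, and $T=L$.

Now fix $x$ and a unit covector $\xi$, and regard $\eps$ as a variable independent of $\psi$. The function $T$ is smooth in $(\eps,x,\xi)$, uniformly for $\psi$ in a bounded subset of $\cZ$. It is the length of a geodesic of $g_{\eps\psi}$ from $\exp_x(X/2)$ to $\exp_x(-X/2)$, where $X\cdot\xi=-\sigma=0$. At $\eps=0$ we have $X=0$, and the geodesic is the great circle $\gamma$ through $x$ in the direction $\xi$. The first variation formula gives
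\[
\partial_\eps T|_{\eps=0}=\int_\gamma\psi-\partial_\eps X|_{\eps=0}\cdot\xi=\cR\psi(ry).
\]
Thus $T=2\pi+\eps\cR\psi(ry)+O(\eps^2)$ in $C^\infty$. Subtracting the value at $r=0$ proves the claim.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:trace}]
By lemma~\ref{lma:time}, the function $G^{-1}((T-L)/\eps)$ vanishes when $ry=0$ and converges to $ry$ in $C^\infty$. Hence it equals $ryD(r,y)$ with $D\to1$ in $C^\infty$.

Put $X=0$ in~\eqref{eq:osc}, use polar coordinates for $\xi$, and replace $\lambda$ by $\lambda/\varrho$. The image of $\mathrm d\theta/2\pi$ under $y=\sin^2\theta$ is $\mu$. We obtain
\[
-2E(t,x,x)=\int_0^1\!\int_0^\infty e^{\ii\lambda(t-T)}(\beta_0+\beta_1)\dd\lambda\dd\mu(y)-2E_\infty(t,x,0).
\]
Here $\beta_0(t,r,y)=-4\pi\varrho^{-1}a_{-1}|_{\lambda=1}$ is real, and $\beta_1(t,r,y,\lambda)$ is bounded in the symbols of order $-1$ on $\lambda\ge0$. We take real parts and use $\operatorname{Re}\int_0^\infty e^{\ii\lambda s}\dd\lambda=\pi\delta(s)$. This gives~\eqref{eq:trace} with $b=\pi\beta_0(T,r,y)$ and
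\[
k(r,y,s)=\operatorname{Re}\Bigl[\int_0^\infty e^{\ii\lambda s}\beta_1(T+s,r,y,\lambda)\dd\lambda-2E_\infty(T+s,x,0)\Bigr].
\]
By~\eqref{eq:leading}, $b\to1$ in $C^\infty$. Differentiation in $r$ preserves the order of the amplitude in this integral, and one differentiation in $s$ raises it to zero. Splitting the integral at $\lambda=1/\abs s$ and integrating by parts in the unbounded piece gives~\eqref{eq:kbound}.
\end{proof}

\section{Proof of Spectral Determination}\label{sec:main}

\subsection{Inversion of the Abel transform}
For $c\in C^\infty([0,1]^2)$ define
\[
A_cf(r)=\int_0^1f(ry)\,c(r,y)\dd\mu(y).
\]
The classical inverse of $A_1$ is
\begin{align*}
Jw(r)&=\Bigl(r\partial_r+\frac12\Bigr)\int_0^1\frac{w(r\eta)}{(1-\eta)^{1/2}}\dd\eta\\
&=w(r)+\frac12\int_0^1\frac{w(r)-w(r\eta)}{(1-\eta)^{3/2}}\dd\eta .
\end{align*}
The second expression follows from an integration by parts. It shows that $J$ is bounded from the H\"older space $C^{j,3/4}[0,1]$ to $C^j[0,1]$ for every $j\ge0$.

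\begin{lemma}\label{lma:abel}
The operator $J$ is injective on $C^1[0,1]$, and
\[
\norm{JA_cf-f}_{C^3}\le C\norm{c-1}_{C^4}\norm f_{C^3}.
\]
\end{lemma}

\begin{proof}
Substituting $a=\eta y$ and changing the order of integration gives
\[
\int_0^1\frac{A_cf(r\eta)}{(1-\eta)^{1/2}}\dd\eta=\int_0^1f(ra)\,\kappa(r,a)\,a^{-1/2}\dd a,
\]
where
\[
\kappa(r,a)=\int_0^1c(r\eta,a/\eta)\dd\mu(y),\qquad\eta=a+(1-a)y .
\]
Since $r\partial_r[f(ra)]=a\partial_a[f(ra)]$, an integration by parts yields
\[
JA_cf(r)=c(r,1)f(r)+\int_0^1f(ra)\,(r\partial_r-a\partial_a)\kappa(r,a)\,a^{-1/2}\dd a .
\]
Both $a\partial_a\eta=a(1-y)$ and $a\partial_a(a/\eta)=ay/\eta^2$ lie in $[0,1]$. Therefore $(r\partial_r-a\partial_a)\kappa$ and its first three derivatives in $r$ are bounded by $C\norm{c-1}_{C^4}$. This proves the estimate.

In particular $JA_1=I$. Both $J$ and $A_1$ send each monomial to a multiple of itself. Thus $A_1J=I$ on polynomials, and by density on $C^1$.
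\end{proof}

\begin{lemma}\label{lma:onto}
There is a fixed compact interval with the following property. For large $n$ and every $w\in\cZ$ there is a real $\varphi\in C^3(\R)$, supported in this interval, such that $\norm\varphi_{C^3}\le C\norm w_{C^8(S^2)}$ and
\begin{equation}\label{eq:onto}
\int\varphi\Bigl(\frac{t-L}\eps\Bigr)W(t,x)\dd t=w(x).
\end{equation}
\end{lemma}

\begin{proof}
Fix a bounded linear extension operator $\mathcal E\colon C^3[0,1]\to C^3(\R)$ whose values are supported in $[-1,2]$. We look for $\varphi$ in the form
\[
\varphi(s)=(\mathcal Ef)\bigl(G^{-1}(s)/D(1,1)\bigr),\qquad f\in C^3[0,1].
\]
The change of variables
\[
\tilde r=r\,\frac{D(r,1)}{D(1,1)},\qquad\tilde y=y\,\frac{D(r,y)}{D(r,1)}
\]
is a diffeomorphism of $[0,1]^2$ converging to the identity in $C^\infty$. The ratios $\tilde y/y$ and $(1-\tilde y)/(1-y)$ converge to $1$ in $C^\infty$, and hence so does $\mathrm d\mu(y)/\mathrm d\mu(\tilde y)$. With $\Theta=(T-L)/\eps$ we have $\varphi(\Theta)=f(\tilde r\tilde y)$. By proposition~\ref{prop:trace}, the left-hand side of~\eqref{eq:onto}, as a function of $\tilde r$, is $A_cf+Bf$. Here $c\to1$ in $C^\infty$ and
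\[
Bf=\iint\varphi\bigl(\Theta(r,y)+s/\eps\bigr)\,k(r,y,s)\dd s\dd\mu(y).
\]

We claim that
\begin{equation}\label{eq:B}
\norm{Bf}_{C^{3,3/4}}\le C\eps^{3/4}\norm f_{C^3}.
\end{equation}
It is enough to prove this in the variable $r$. Since $\Theta$ is bounded in $C^\infty$, each derivative of $Bf$ of order at most three is a sum of terms
\[
I(r)=\iint\varphi^{(j)}\bigl(\Theta(r,y)+s/\eps\bigr)\,k_1(r,y,s)\dd s\dd\mu(y),\qquad j\le3,
\]
in which $k_1$ satisfies~\eqref{eq:kbound}. The integrand is supported in $\abs s\le C\eps$, so $\abs I\le C\eps\log(1/\eps)\norm f_{C^3}$.

In $I(r')$ shift $s$ by $d=\eps(\Theta(r,y)-\Theta(r',y))$. Then $\abs d\le C\eps\abs{r-r'}$, and
\[
\abs{I(r')-I(r)}\le C\norm f_{C^3}\sup_y\int_{\abs s\le C\eps}\abs{k_1(r',y,s+d)-k_1(r,y,s)}\dd s .
\]
We change the arguments of $k_1$ one at a time and split the integral at $\abs s=2\abs d$. By~\eqref{eq:kbound} it is at most
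\[
C\abs d\log(1/\abs d)+C\abs{r-r'}\,\eps\log(1/\eps)\le C\eps^{3/4}\abs{r-r'}^{3/4}.
\]
This proves~\eqref{eq:B}.

By lemma~\ref{lma:abel} and~\eqref{eq:B}, $J(A_c+B)$ converges to the identity in the operator norm on $C^3[0,1]$. We can therefore solve $J(A_c+B)f=Jw$ with
\[
\norm f_{C^3}\le C\norm w_{C^4[0,1]}\le C\norm w_{C^8(S^2)} .
\]
Since $J$ is injective, $(A_c+B)f=w$.
\end{proof}

\subsection{A quadratic estimate}
We now compare $g_u$ with an isospectral metric. No bound on the derivatives of the second metric is needed.

\begin{lemma}\label{lma:quadratic}
Let $\tilde u\in C^\infty(S^2)$ satisfy $\norm{\tilde u}_\infty\le1$, and suppose that $g_{\tilde u}$ is isospectral to $g_u$. Then $h=\tilde u-u$ satisfies
\[
\Bigl\lvert\int wh\dd A\Bigr\rvert\le C\eps^{-1}\norm w_{C^8}\norm h_\infty^2\qquad\text{for all }w\in\cZ .
\]
\end{lemma}

\begin{proof}
Put $\rho=e^{2u}$ and $\tilde\rho=e^{2\tilde u}$. Let $\tilde e_k$ be real eigenfunctions of $\Delta_{\tilde u}$ with eigenvalues $\lambda_k^2$, orthonormal for $\tilde\rho\dd A$. The Dirichlet integral is conformally invariant. Hence $(e_j/\lambda_j)_{j\ge1}$ and $(\tilde e_k/\lambda_k)_{k\ge1}$ are orthonormal bases of the same Hilbert space $H^1/\R$. For $j,k\ge1$ put
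\[
U_{jk}=\frac1{\lambda_j\lambda_k}\int\nabla e_j\cdot\nabla\tilde e_k\dd A,\qquad d_{jk}=\log\frac{\lambda_j}{\lambda_k}.
\]
All row and column sums of the matrix $(U_{jk}^2)$ equal one. The eigenvalue equations give
\[
\int\rho\,e_j\tilde e_k\dd A=U_{jk}e^{-d_{jk}},\qquad\int\tilde\rho\,e_j\tilde e_k\dd A=U_{jk}e^{d_{jk}}.
\]
Thus $\int(\tilde\rho-\rho)e_j\tilde e_k\dd A=2U_{jk}\sinh d_{jk}$. Bessel's inequality in each basis yields
\begin{equation}\label{eq:bessel}
\sup_j\sum_kU_{jk}^2\sinh^2d_{jk}+\sup_k\sum_jU_{jk}^2\sinh^2d_{jk}\le C\norm h_\infty^2 .
\end{equation}

Next apply Parseval's identity to $e_j$ in $L^2(\tilde\rho\dd A)$. The squared norm is $1+2\int h\rho e_j^2\dd A+O(\norm h_\infty^2)$. The constant eigenfunction contributes $O(\norm h_\infty^2)$, because $\int\rho e_j\dd A=0$. The other eigenfunctions contribute $\sum_kU_{jk}^2e^{2d_{jk}}$. Using $0\le e^{2d}-1-2d\le4\sinh^2d$ and~\eqref{eq:bessel}, we find
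\begin{equation}\label{eq:first}
\sum_kU_{jk}^2d_{jk}=\int h\rho\,e_j^2\dd A+O(\norm h_\infty^2),
\end{equation}
uniformly in $j$.

We may assume $\norm w_{C^8}=1$. Apply lemma~\ref{lma:onto} to $w/\rho$, and put
\begin{align*}
F(\lambda)&=-\frac2\lambda\int\varphi\Bigl(\frac{t-L}\eps\Bigr)\cos(t\lambda)\dd t\\
&=-\frac{2\eps}\lambda\operatorname{Re}\Bigl[e^{\ii L\lambda}\int\varphi(s)e^{\ii\eps\lambda s}\dd s\Bigr].
\end{align*}
For $\lambda\ge1$ we have
\[
\abs{F(\lambda)}+\abs{\lambda F'(\lambda)}\le\omega(\lambda):=C\eps(1+\eps\lambda)^{-3}.
\]
The min-max principle gives $\lambda_j\ge\max(1,\sqrt j/C)$ for $j\ge1$, so
\begin{equation}\label{eq:omega}
\sum_{j\ge1}\omega(\lambda_j)\le C\eps^{-1}.
\end{equation}
For fixed $n$ these bounds show that $\sum_jF(\lambda_j)e_j^2$ converges in $L^1$ and depends continuously on $\varphi\in C^3$. Approximating $\varphi$ by smooth functions, we see that~\eqref{eq:onto} means
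\begin{equation}\label{eq:expansion}
w=\sum_{j\ge1}F(\lambda_j)\,\rho\,e_j^2\qquad\text{in }L^1 .
\end{equation}

Let $\Phi(s)=-\int_s^\infty F(e^{s'})\dd s'$. For fixed $n$ we have $\Phi(\log\lambda)=O(\lambda^{-3})$, so the sequence $\Phi(\log\lambda_j)$ is absolutely summable. Consequently
\[
\sum_{j,k}U_{jk}^2\bigl[\Phi(\log\lambda_j)-\Phi(\log\lambda_k)\bigr]=0 .
\]
Since $\omega$ is decreasing, Taylor's formula shows that the bracket differs from $F(\lambda_j)d_{jk}$ by at most $(\omega(\lambda_j)+\omega(\lambda_k))d_{jk}^2$. By~\eqref{eq:bessel} and~\eqref{eq:omega},
\[
\Bigl\lvert\sum_jF(\lambda_j)\sum_kU_{jk}^2d_{jk}\Bigr\rvert\le C\eps^{-1}\norm h_\infty^2 .
\]
Inserting~\eqref{eq:first} and using~\eqref{eq:omega} and~\eqref{eq:expansion} proves the lemma.
\end{proof}

\subsection{Normalization of the competitor}
We use the following published results. A function $v$ is called \emph{balanced} if $\int x_ie^{2v}\dd A=0$ for $i=1,2,3$.
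\begin{itemize}
\item The spectrum of a closed manifold determines its dimension, its volume and its number of components. For a surface it also determines the integrals of $K$ and $K^2$, by the heat trace expansion~\cite{MS}.
\item Every smooth metric on $S^2$ is isometric to some $g_v$ with $v$ balanced. This follows from uniformization and Hersch's lemma~\cite{He}.
\item If $g_v$ has area $4\pi$, Polyakov's formula~\cite{OPS1} states that
\[
\mathcal P(v):=\int(\abs{\nabla v}^2+2v)\dd A=12\pi(\log\det\Delta-\log\det\Delta_v).
\]
\item There is $\alpha<1$ such that $\int(\alpha\abs{\nabla v}^2+2v)\dd A\ge0$ whenever $v$ is balanced and $g_v$ has area $4\pi$. This is due to Chang and Yang~\cite{CY}. By~\cite{GM} one may take $\alpha=1/2$.
\end{itemize}
In particular, $\mathcal P$ and
\[
Q(v)=\int(K_v-1)^2e^{2v}\dd A=\int(\Delta v+1-e^{2v})^2e^{-2v}\dd A
\]
are spectral invariants of metrics of area $4\pi$.

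\begin{lemma}\label{lma:gauge}
Suppose that $g_u$ has area $4\pi$, and that for each $n$ a closed manifold isospectral to $(S^2,g_u)$ is given. Then this manifold is isometric to $(S^2,g_{\tilde u})$, where $\tilde u$ is balanced, $\tilde u\to0$ in $H^2$, and $N_1(\tilde u)=N_1(u)$.
\end{lemma}

\begin{proof}
The manifold is a connected surface of Euler characteristic two and area $4\pi$. It is therefore isometric to $(S^2,g_{\tilde u})$ with $\tilde u$ balanced. We have
\[
(1-\alpha)\int\abs{\nabla\tilde u}^2\dd A\le\mathcal P(\tilde u)=\mathcal P(u)\to0 .
\]
It follows that $\int\tilde u\dd A\to0$ as well, so $\tilde u\to0$ in $H^1$. By the Moser--Trudinger inequality, $e^{\abs{\tilde u}}$ is bounded in $L^p$ for every finite $p$. Since $\abs{e^{2\tilde u}-1}\le2\abs{\tilde u}e^{2\abs{\tilde u}}$, we get $e^{2\tilde u}\to1$ in $L^2$. In the equation
\[
\Delta\tilde u=\bigl[(K_{\tilde u}-1)e^{\tilde u}\bigr]e^{\tilde u}+e^{2\tilde u}-1
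\]
the bracket has squared $L^2$ norm $Q(\tilde u)=Q(u)\to0$. Thus $\Delta\tilde u\to0$ in $L^{3/2}$, and $\tilde u\to0$ in $W^{2,3/2}\subset L^\infty$. The same equation now gives $\tilde u\to0$ in $H^2$.

The symmetric operators $N_1(\tilde u)$ and $N_1(u)$ have the same eigenvalues. The group $O(3)$ acts on $\cH_1$ as its full orthogonal group. Composing $\tilde u$ with an element of $O(3)$ therefore makes the two operators equal, and it preserves the other properties.
\end{proof}

\subsection{Spectral determination}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Suppose that the theorem fails. Since $\cZ$ is metrizable, there is a sequence~\eqref{eq:seq} such that no $g_u$ is spectrally determined. We rescale the metrics to have area $4\pi$. This subtracts from $\psi_n$ a constant converging to the mean of $\psi_*$, and does not affect the precession condition.

Choose non-isometric isospectral competitors and normalize them by lemma~\ref{lma:gauge}. Then $h=\tilde u-u$ is non-zero and tends to zero in $H^2$. Write $\norm h=\norm h_{H^2}$, and define linear functionals on $\cZ$ by
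\[
\ell_n(w)=\frac\eps{\norm h^2}\int wh\dd A .
\]
By lemma~\ref{lma:quadratic} and the Sobolev embedding,
\begin{equation}\label{eq:equi}
\abs{\ell_n(w)}\le C\norm w_{C^8}.
\end{equation}

We first show that $\ell_n(w)\to0$ for every $w\in\cZ$. For fixed $l$ and $m$ put
\[
\nu_{l,m}=\frac\eps{\norm h^2}\bigl(\cF_{l,m}(\tilde u)-\cF_{l,m}(u)\bigr).
\]
Taylor's formula in $H^2$ gives $\nu_{l,m}=\ell_n(w_{l,m})+O(\eps)$. By lemma~\ref{lma:gradient} and~\eqref{eq:equi},
\begin{equation}\label{eq:nu}
\nu_{l,m}=-2l(l+1)\,\ell_n(S_{l,m})+o(1).
\end{equation}
Our normalization gives $\nu_{1,1}=0$. Since $S_{1,1}$ is a positive multiple of $r$, we obtain $\ell_n(r)\to0$. Now~\eqref{eq:sumrule} and~\eqref{eq:nu} imply, for every fixed $l$,
\begin{equation}\label{eq:weighted}
\sum_{m=0}^lm^2\nu_{l,m}\to0 .
\end{equation}

Fix $l\ge l_0$. The operator $N_l(u)$ commutes with $\Gamma$, and it acts on $\cH_{l,m}$ as the scalar
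\[
l(l+1)\bigl(1-2\eps\,b_{l,m}(\psi_*)\bigr)+o(\eps).
\]
By lemma~\ref{lma:order} these scalars are monotone in $m$ for large $n$. Thus the projections $\sum_{m\ge j}\Pi_{l,m}$ either all correspond to the largest eigenvalues of $N_l(u)$, or all correspond to the smallest ones.

Ky Fan's inequality~\cite{Fan} states that, for a symmetric matrix $N$ and an orthogonal projection $\Pi$ of rank $d$, the number $\Tr(\Pi N)$ lies between the sums of the $d$ smallest and the $d$ largest eigenvalues of $N$. The operators $N_l(\tilde u)$ and $N_l(u)$ have the same eigenvalues. Hence the numbers
\[
s_j=\sum_{m=j}^l\nu_{l,m},\qquad0\le j\le l,
\]
are either all non-positive or all non-negative, and $s_0=0$. On the other hand,
\[
\sum_{j=1}^l(2j-1)s_j=\sum_{m=0}^lm^2\nu_{l,m}\to0
\]
by~\eqref{eq:weighted}. Therefore every $s_j$ tends to zero, and so does every $\nu_{l,m}$. By~\eqref{eq:nu}, $\ell_n(w)\to0$ for every polynomial $w$ in $r$ of degree at most $l$. Here $l\ge l_0$ is arbitrary, and polynomials in $r$ are dense in $\cZ$. With~\eqref{eq:equi} we conclude that
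\begin{equation}\label{eq:vanish}
\ell_n(w_n)\to0\qquad\text{for every convergent sequence $w_n$ in }\cZ .
\end{equation}

It remains to use the invariant $Q$. It is smooth on $H^2$, and its quadratic Taylor term at zero is $\norm{(\Delta-2)v}_{L^2}^2$. Its differential at $u$ is
\[
\mathrm dQ(u)h=\eps\int w_nh\dd A,\qquad
w_n=\frac2\eps\bigl(\Delta K_u-(K_u^2-1)e^{2u}\bigr).
\]
Since $w_n\to2(\Delta-2)^2\psi_*$ in $\cZ$, we get from~\eqref{eq:vanish} that
\[
\mathrm dQ(u)h=\norm h^2\ell_n(w_n)=o(\norm h^2).
\]
The segment from $u$ to $\tilde u$ tends to zero in $H^2$, so Taylor's formula gives
\[
0=Q(\tilde u)-Q(u)=\norm{(\Delta-2)h}_{L^2}^2+o(\norm h^2).
\]
The kernel of $\Delta-2$ is $\cH_1$. Therefore $\norm{h-\Pi_1h}=o(\norm h)$.

Finally, $\tilde u$ is balanced by construction and $u$ is balanced by symmetry. Hence
\[
0=\int x_i(e^{2\tilde u}-e^{2u})\dd A=2\int x_ih\dd A+o(\norm h),\qquad i=1,2,3,
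\]
so that $\norm{\Pi_1h}=o(\norm h)$. We have shown that $\norm h=o(\norm h)$, which is impossible since $h\neq0$.
\end{proof}

\appendix

\section{Ordering within a cluster}\label{app:order}

\begin{proof}[Proof of lemma~\ref{lma:order}]
For $0\le m<l$ consider the difference quotient in the variable $q=m^2/l^2$,
\[
D_{l,m}(\psi)=\frac{l^2}{2m+1}\bigl(b_{l,m+1}(\psi)-b_{l,m}(\psi)\bigr).
\]
By the precession condition, it suffices to show that for every fixed $\psi\in\cZ$
\begin{equation}\label{eq:quotient}
\lim_{l\to\infty}\ \max_{0\le m<l}\ \Bigl\lvert D_{l,m}(\psi)-\frac1{2\pi}(\cR\psi)'(m^2/l^2)\Bigr\rvert=0 .
\end{equation}

In terms of the normalized complex spherical harmonics we have $b_{l,m}(\psi)=\int\psi\abs{Y_l^m}^2\dd A$ and
\[
zY_j^m=\alpha_{j+1}Y_{j+1}^m+\alpha_jY_{j-1}^m,\qquad\alpha_j^2=\frac{j^2-m^2}{4j^2-1}.
\]
For $k\le l$, the number $b_{l,m}(z^{2k})$ is therefore a sum over the $\binom{2k}k$ nearest neighbor walks of length $2k$ from $l$ to $l$. Each walk contributes the product of $\alpha_j^2$ over its $k$ upward steps $j-1\to j$. Walks that pass below $m$ contribute zero, since $\alpha_m=0$. It follows that $b_{l,m}(z^{2k})$ is a polynomial of degree at most $k$ in $q=m^2/l^2$. As $l\to\infty$, its coefficients converge to those of
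\[
\binom{2k}k\Bigl(\frac{1-q}4\Bigr)^k=\frac1{2\pi}\cR(z^{2k})(q).
\]
This proves~\eqref{eq:quotient} for polynomials in $z^2$.

Next we show that every polynomial $\psi$ of degree $k\ge1$ in $z^2$ satisfies
\begin{equation}\label{eq:markov}
\abs{D_{l,m}(\psi)}\le32k^4\norm\psi_\infty\qquad\text{for all $l$ and $m$}.
\end{equation}
If $l<4k^2$, this follows from $\abs{b_{l,m}(\psi)}\le\norm\psi_\infty$. If $l\ge4k^2$, write $b_{l,m}(\psi)=p(m^2/l^2)$ with $\deg p\le k$, and let $M$ be the maximum of $\abs p$ on $[0,1]$. The polynomial $p(t^2)$ is bounded by $\norm\psi_\infty$ at the points $t=m/l$, $\abs m\le l$. By Markov's inequality its derivative on $[-1,1]$ is bounded by $4k^2M$. Hence $M\le\norm\psi_\infty+2k^2M/l$, and so $M\le2\norm\psi_\infty$. Markov's inequality on $[0,1]$ now gives $\abs{p'}\le4k^2\norm\psi_\infty$, which implies~\eqref{eq:markov}.

A general $\psi\in\cZ$ has an expansion in the Chebyshev polynomials of $2z^2-1$ with rapidly decreasing coefficients, and this expansion converges in $\cZ$. By~\eqref{eq:markov}, the contribution of its tail to $D_{l,m}(\psi)$ is small uniformly in $l$ and $m$. Thus~\eqref{eq:quotient} follows from the polynomial case.
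\end{proof}

\section{Ellipsoids and surfaces with monotone curvature}\label{app:examples}

Let $u_\tau\in\cZ$ be a smooth family with $u_0=0$, and suppose that $\psi=\partial_\tau u_\tau|_{\tau=0}$ satisfies the precession condition. Then $u_\tau/\abs\tau\to\pm\psi$ in $\cZ$ as $\tau\to0^\pm$. Theorem~\ref{thm:main}, applied to $\psi$ and to $-\psi$, shows that $g_{u_\tau}$ is spectrally determined for small $\tau\ne0$. If $\psi=f(z^2)$, then by~\eqref{eq:funk}
\[
(\cR\psi)'(q)=-\int_0^{2\pi}f'\bigl((1-q)\sin^2t\bigr)\sin^2t\dd t .
\]
So in both proofs below it is enough to check that $f'$ has no zero in $[0,1]$.

\begin{proof}[Proof of theorem~\ref{thm:ellipsoid}]
Put $\tau=c^2-1$ and $\zeta=x_3/c$, and let $\phi$ be the longitude. The induced metric is
\[
\frac{1+\tau(1-\zeta^2)}{1-\zeta^2}\dd\zeta^2+(1-\zeta^2)\dd\phi^2 .
\]
Define
\[
\beta(\zeta)=\int_0^\zeta\frac{\tau\dd s}{1+\sqrt{1+\tau(1-s^2)}},\qquad
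z=\frac{\zeta+\tanh\beta(\zeta)}{1+\zeta\tanh\beta(\zeta)} .
\]
For small $\tau$ the map $\zeta\mapsto z$ is an odd diffeomorphism of $[-1,1]$. It depends smoothly on $\tau$ and is the identity at $\tau=0$. Since $\operatorname{artanh}z=\operatorname{artanh}\zeta+\beta$, we have
\[
\frac{\mathrm dz}{1-z^2}=\frac{\sqrt{1+\tau(1-\zeta^2)}}{1-\zeta^2}\dd\zeta .
\]
In the coordinates $(z,\phi)$ the metric is therefore $g_{u_\tau}$, where
\[
e^{u_\tau}=\Bigl(\frac{1-\zeta^2}{1-z^2}\Bigr)^{1/2}=\cosh\beta+\zeta\sinh\beta .
\]
This is a smooth family in $\cZ$ with $u_0=0$ and $\psi=z^2/2$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:curvature}]
As a function of $z$, the derivative of the curvature at $\tau=0$ is
\[
\kappa=(\Delta-2)\psi=-(1-z^2)\psi''+2z\psi'-2\psi .
\]
Differentiation gives $((1-z^2)^2\psi'')'=-(1-z^2)\kappa'$, and hence
\[
(1-z^2)^2\psi''(z)=\int_z^1(1-s^2)\kappa'(s)\dd s .
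\]
After changing the sign of $\tau$ if necessary, $\kappa'$ is non-negative and not identically zero on $[0,1]$. Then $\psi''\ge0$ on $[0,1]$ and $\psi''(0)>0$. Since $\psi'(0)=0$, the function $f'(z^2)=\psi'(z)/(2z)$ is positive on $[0,1]$.
\end{proof}

\end{document}
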